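\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
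\DeclareMathOperator{\gr}{gr}

\title{Sharp threshold and universality for two-layer perceptron networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how many randomly labelled patterns can be stored by a fully connected two-layer network of threshold units. With $N$ gaussian inputs and $K$ hidden units, $1\ll K\ll N$, the capacity is $(1/2+o(1))\log_2K$ patterns per weight. The threshold is the same for the committee machine as for networks with arbitrary output weights and biases, and it is universal over subgaussian disorder when $K\le N^{1/100}$. The bounds of Baum (1988) and Mitchison--Durbin (1989) placed the capacity between a constant and $\log_2K$, and the replica method predicted the order $(\log K)^{1/2}$. We also show that the capacity of the tree committee machine is bounded in $K$, contrary to the prediction $(16/\pi)(\log K)^{1/2}$ of Monasson--Zecchina (1995).
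\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \textbf{storage capacity} of a neural network is the number of randomly labelled patterns, per weight, that it can classify without error. A single threshold unit with real weights has capacity $2$ \cite{Cov65}. Gardner \cite{Gar88} recovered this value by the replica method, which was then applied to units with $\pm1$ weights \cite{KM89} and to networks with a hidden layer \cite{BHS92,EKT92}. The basic network of the latter kind is the \textbf{committee machine}, whose output is the majority vote of $K$ perceptrons. Its capacity was predicted to grow like $(\log K)^{1/2}$, both when the voters read disjoint sets of inputs (the \textbf{tree} machine \cite{MZ95,MZ96}) and when they all read the whole input (the \textbf{fully connected} machine \cite{Urb97,XKO97}).

For a single unit, much of this program is now rigorous. Nakajima and Sun \cite{NS23} proved that Ising perceptron models have a sharp threshold sequence which is universal over subgaussian disorder, and the threshold of the classical model has since been located \cite{DS25,Hua24,Shm26}. With a hidden layer, even the order of magnitude of the capacity has remained open. For fully connected networks, Baum's construction \cite{Bau88} stores a constant number of patterns per weight, while counting \cite{MD89,BH89} allows up to $(1+o(1))\log_2K$.

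This paper locates the threshold for wide two-layer networks. We prove the following.
\begin{itemize}
\item The fully connected committee machine has a \textbf{sharp threshold} at $(1/2+o(1))\log_2K$ patterns per weight, for $1\ll K\ll N$. Allowing real output weights and biases does not move it.
\item The threshold is \textbf{universal} over subgaussian disorder, for $K\le N^{1/100}$.
\item The tree committee machine has \textbf{bounded capacity}.
\end{itemize}
Thus both $(\log K)^{1/2}$ predictions are false, in opposite directions, and the counting bound is too large by a factor of exactly two.

In \S\ref{ss:estimates} we define the models, state our two main estimates, and explain the ideas behind them. The results on thresholds are in \S\ref{ss:thresholds}, and earlier work is discussed in \S\ref{ss:related}.

\subsection{Storage and entropy estimates for two-layer networks}\label{ss:estimates}

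Set $\sgn(0)=1$. A \textbf{two-layer threshold network} with $N$ inputs and $K$ hidden units is a function
\begin{equation}\label{e:net}
f(x)=\sgn\bigg(a_0+\sum_{k\le K}a_k\sgn\big((w_k,x)-b_k\big)\bigg),\qquad x\in\R^N,
\end{equation}
with $w_k\in\R^N$ and $a_k,b_k\in\R$. We write $\cT=\cT_{N,K}$ for this class. For odd $K$, the \textbf{(fully connected) committee machine} is the subclass $\cC=\cC_{N,K}$ of functions
\[
f(x)=\sgn\bigg(\sum_{k\le K}\sgn(w_k,x)\bigg),\qquad |w_k|=1.
\]
The data are i.i.d.\ patterns $\xi,\xi^1,\xi^2,\ldots$ in $\R^N$ and, independently of these, i.i.d.\ uniform labels $y_1,y_2,\ldots$ in $\{-1,+1\}$. We work with the same disorder as \cite{NS23}.

\begin{ass}\label{a:subg}
The coordinates of $\xi$ are i.i.d.\ samples from a fixed subgaussian law with mean zero and variance one. We speak of \textbf{gaussian disorder} when this law is $\cN(0,1)$.
\end{ass}

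A function $f$ \textbf{stores} $M$ patterns if $f(\xi^\mu)=y_\mu$ for all $\mu\le M$. For a class $\mathcal F$, let $M_\star(\mathcal F)$ be the largest $M$ for which some $f\in\mathcal F$ does so. The \textbf{capacity} of a fully connected class is the random variable
\[
\alpha(\mathcal F)=\frac{M_\star(\mathcal F)}{NK}.
\]
Assumption~\ref{a:subg} is in force throughout, and $C,c$ denote positive constants depending at most on the law of $\xi_1$. ``With high probability'' refers to the limit $N\to\infty$, along any sequence $K=K_N$ in the stated range. Constant sequences are allowed, so our results cover the order of limits used in physics, $N\to\infty$ followed by $K\to\infty$.

\begin{thm}[storage]\label{t:lower}
There is a constant $K_0$ with the following property. Let $K\ge K_0$ be odd. Suppose that $K\le N^{1/100}$, or that the disorder is gaussian and $\log K\le N^{1/300}$. Then with high probability
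\[
\alpha(\cC)\ge\tfrac12\log_2K-300\log\log K.
\]
\end{thm}

The second estimate concerns the pseudometric $\dist(f,f')=\P(f(\xi)\ne f'(\xi))$.

\begin{thm}[metric entropy]\label{t:entropy}
For each $\epsilon>0$ there is a constant $K_0$ such that, if
\begin{equation}\label{e:range}
K_0\le K\le N^{1/100},\qquad\text{or the disorder is gaussian and }K_0\le K\le N/K_0,
\end{equation}
then $(\cT,\dist)$ contains an $\epsilon$-net of cardinality at most $K^{(1/2+\epsilon)NK}$.
\end{thm}

Theorem~\ref{t:lower} rests on pairing the hidden units. The votes of two nearly antiparallel units cancel outside a thin double wedge. We use about $K/2$ wedges of total measure $\log2$, so that their union contains a given pattern with probability about $1/2$. The direction of each wedge carries about $N\log_2K$ bits. If two such networks share a fraction $t$ of their wedges, they agree on a pattern with probability about $2^{t-1}$. This exponent is linear in $t$, as is the entropy cost of sharing. For that reason the second moment method works until all $\frac12NK\log_2K$ bits are used.

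Theorem~\ref{t:entropy} says that no other arrangement of the units does better. The counting bound charges $N\log_2K$ bits for each unit, which amounts to specifying it with accuracy $1/K$. We show, roughly, that accuracy $(\theta_k/K)^{1/2}$ is enough, where $\theta_k$ is the angle between the $k$-th hyperplane and its nearest neighbor. An isolated unit therefore costs half as much. A unit that needs higher accuracy has a close neighbor with which it shares the cost. A determinant inequality (Lemma~\ref{l:det}) shows that these two effects balance, whatever the angles are.

The main step is to justify this accuracy for arbitrary real output weights and arbitrary linear dependencies among the $w_k$. We construct a gaussian noise adapted to their Gram matrix. On a typical input, only a sparse set of units is close enough to threshold to be affected, and on that set the noise is almost independent across units. We can then apply the noise stability of weighted majority \cite{Per04}.

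\subsection{Sharp threshold, universality, and the tree machine}\label{ss:thresholds}

The two estimates combine to give our main result.

\begin{thm}[sharp threshold and universality]\label{t:main}
For each $\epsilon>0$ there is a constant $K_0$ such that, if $K$ is odd and satisfies \eqref{e:range}, then with high probability
\[
\Big(\frac12-\epsilon\Big)\log_2K\le\alpha(\cC)\le\alpha(\cT)\le\Big(\frac12+\epsilon\Big)\log_2K.
\]
\end{thm}

The threshold is sharp in the sense that the width of the window is negligible compared with its location as $K\to\infty$. We do not address the convergence of $\alpha(\cC)$ for fixed $K$. For wider networks we obtain the order of the capacity but not the constant. The same holds for the class $\cR$ of \textbf{ReLU networks}, defined by replacing the inner $\sgn(t)$ in \eqref{e:net} with $t_+=\max\{t,0\}$.

\begin{cor}\label{c:wide}
Under the hypotheses of Theorem~\ref{t:lower}, with a possibly larger $K_0$, we have with high probability
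\begin{align*}
\tfrac12\log_2K-C\log\log K&\le\alpha(\cT)\le\log_2K+C\log\log K,\\
\tfrac13\log_2K-C\log\log K&\le\alpha(\cR)\le\log_2K+C\log\log K.
\end{align*}
\end{cor}

In this range, then, the number of hidden units needed to memorize $M$ random examples is of order $M/(N\log(M/N))$.

Finally, suppose that $K$ divides $N$, and split $x\in\R^N$ into blocks $x^{(1)},\ldots,x^{(K)}$ of length $N/K$. Let $\cT_{\mathrm{tree}}$ be the class of functions
\[
f(x)=\sgn\bigg(\sum_{k\le K}a_k\sgn(w_k,x^{(k)})\bigg),\qquad |w_k|=1,\quad\sum_{k\le K}a_k^2=1.
\]
The tree committee machine is the case of equal $a_k$. It has $N$ weights, so its capacity is $M_\star/N$.

\begin{thm}[tree machine]\label{t:tree}
There is a constant $C$, independent of $N$ and $K$, such that
\[
\P\big(M_\star(\cT_{\mathrm{tree}})\ge CN\big)\le\exp(-N/K).
\]
\end{thm}

The proof of Theorem~\ref{t:tree} is a short application of standard tools.

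\subsection{Related work}\label{ss:related}

The capacity predicted in \cite{KM89} for the zero-margin Ising perceptron follows from the bounds of \cite{DS25,Hua24}, whose numerical conditions are verified in \cite{Shm26}. Variational formulas for the free energy of a single unit are now available at all densities; see \cite{Ope26,CM26} and the references in the latter. These works do not treat hidden layers.

For committee machines, the replica symmetric calculations of \cite{BHS92,EKT92} violate the counting bound of \cite{MD89} when $K$ is large. Monasson and Zecchina \cite{MZ95,MZ96} instead counted internal representations, and obtained $(16/\pi)(\log K)^{1/2}$ for the tree. Their method gives the order $(\log K)^{1/2}$ for the fully connected machine as well \cite{Urb97,XKO97}. The divergence of the tree capacity has been regarded as a basic difference between threshold units and smoother ones \cite{BMZ19,ZP21}. Stojnic \cite{Sto23} proved that the replica symmetric values for the tree are upper bounds, improving on \cite{MD89} for $K=3,5$.

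For points in general position, $O(M/N)$ hidden units suffice to store $M\ge N$ labels, with threshold units \cite{Bau88} or ReLUs \cite{BELM20}. Deeper threshold networks are studied in \cite{Ver20,RSPK21}. The closest antecedent of Theorem~\ref{t:lower} is Sakurai's theorem \cite{Sak93} that the VC dimension of $\cT$ has order $NK\log K$. That result uses specially placed points and gives no lower bound for random ones.

We borrow several ideas. Cancelling pairs of units go back to Baum \cite{Bau88}, who places about $N$ points between the two hyperplanes. Our second moment calculation is related to the one for symmetric perceptrons \cite{APZ19}, and the treatment of saturated patterns in Lemma~\ref{l:light} is in the spirit of \cite{Bec91}. Lemma~\ref{l:peres} is the theorem of Peres \cite{Per04}, in a form for product measures that is essentially due to \cite{BOW10}. The rescaling in Lemma~\ref{l:scales} resembles those of \cite{For02,CLM15}. Lemma~\ref{l:regularize} is a version of the critical index method \cite{Ser07,GOWZ10}, and Theorem~\ref{t:tree} uses Rademacher averages as in \cite{BM02}.

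\subsection*{Organization}
\begin{itemize}
\item Section~\ref{s:prelim} reviews classical estimates and applies them to prove Theorem~\ref{t:tree}.
\item Section~\ref{s:lower} constructs the networks of Theorem~\ref{t:lower} and deduces Corollary~\ref{c:wide}.
\item Section~\ref{s:noise} establishes the noise stability estimate, Proposition~\ref{p:noise}.
\item Section~\ref{s:upper} proves Theorems~\ref{t:entropy} and \ref{t:main}.
\end{itemize}

\section{Classical estimates and the tree machine}\label{s:prelim}

We collect facts about half-spaces in \S\ref{ss:vc} and comparison estimates in \S\ref{ss:compare}. The tree machine is treated in \S\ref{ss:tree}. From now on $\ell=\log K$, and $g$ denotes a standard gaussian variable or vector. We use the standard concentration inequalities of \cite{BLM13,Ver18} freely.

\subsection{Half-spaces}\label{ss:vc}

The functions $h(x)=\sgn((w,x)-b)$ on $\R^d$ form a class of VC dimension $d+1$. This has the following consequences; see \cite[\S8.3]{Ver18}.
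\begin{enumerate}[(V1)]
\item The class has at most $(en/(d+1))^{d+1}$ restrictions to any $n\ge d+1$ points.
\item For any probability measure on $\R^d$ and $0<t\le1/2$, the class has a $t$-net, for the probability of disagreement, of size at most $t^{-C(d+1)}$.
\item For any points $x_1,\ldots,x_n$ and i.i.d.\ uniform signs $\varepsilon_i$, we have $\E\sup_h|\sum_i\varepsilon_ih(x_i)|^2\le Cdn$.
\end{enumerate}
(The bound (V3) is usually stated for the first moment. The variance of the supremum is at most $n$, by bounded differences.) Applying (V1) to both layers, the number of restrictions of $\cT$ to $n>\max\{N,K\}$ points is at most
\begin{equation}\label{e:growth}
\gr(n)=\Big(\frac{en}{N+1}\Big)^{(N+1)K}\Big(\frac{en}{K+1}\Big)^{K+1}.
\end{equation}

\subsection{Comparison estimates}\label{ss:compare}

For probability measures $\Lambda,\Pi$ and an event $E$ with $\Lambda(E)>0$, data processing for relative entropy gives
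\begin{equation}\label{e:dpi}
\Pi(E)\ge\exp\bigg(-\frac{\KL(\Lambda\,|\,\Pi)+\log2}{\Lambda(E)}\bigg).
\end{equation}
For any covariance matrix $S$ we have
\begin{equation}\label{e:tv}
d_{\mathrm{TV}}\big(\cN(0,S),\cN(0,I)\big)\le2\|S-I\|_{\HS}.
\end{equation}
Indeed, if $\|S-I\|_{\HS}\le1/2$ then the relative entropy is at most $\|S-I\|_{\HS}^2/2$, and Pinsker's inequality applies.

\begin{lem}\label{l:clt}
Let $p\le2K$ and $d\le N$. Let $w_1,\ldots,w_p\in\R^d$ satisfy $1/2\le|w_k|\le2$ and $\|w_k\|_\infty\le K^{-10}$, and let $b\in\R^p$. The laws of $(\sgn((w_k,x)-b_k))_{k\le p}$ for $x=(\xi_1,\ldots,\xi_d)$ and for $x=g$ are within $C/K$ in total variation.
\end{lem}

\begin{proof}
Extend $\Psi:\{-1,+1\}^p\to[0,1]$ multilinearly to $[-1,1]^p$, where its partial derivatives of all orders are bounded by one. Let $t=K^{-2}$. Choose a smooth $\chi:\R\to[-1,1]$ that equals $\sgn$ outside $[-t,t]$ and has $|\chi^{(j)}|\le Ct^{-j}$ for $j\le3$. By the Berry--Esseen theorem, $\P(|(w_k,x)-b_k|\le t)\le Ct$ under both laws. So replacing $\sgn$ by $\chi$ changes the mean of $\Psi$ by at most $C/K$. After this replacement, exchange the coordinates of $\xi$ for gaussians one at a time, and Taylor expand to third order. The total error is at most
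\[
Ct^{-3}\sum_{i\le d}\Big(\sum_{k\le p}|w_{ki}|\Big)^3\le Ct^{-3}p^3K^{-10}\le C/K.\qedhere
\]
\end{proof}

\subsection{Bounded capacity of the tree machine}\label{ss:tree}

\begin{proof}[Proof of Theorem~\ref{t:tree}]
Write $h(x)=\sum_ka_k\sgn(w_k,x^{(k)})$. Each $(w_k,\xi^{(k)})$ has mean zero, variance one and bounded fourth moment, so it takes each sign with probability at least $c$. If $\xi'$ is an independent copy of $\xi$, then $h(\xi)-h(\xi')$ is a sum of independent symmetric terms, with variance at least $c$ and fourth moment at most $C$. H\"older's inequality gives $\E|h(\xi)|\ge\frac12\E|h(\xi)-h(\xi')|\ge2c_0$, for a constant $c_0>0$. Let
\[
D=\sup_h\bigg\{\frac{\E|h(\xi)|}2-\frac1M\sum_{\mu\le M}\big(-y_\mu h(\xi^\mu)\big)_+\bigg\}.
\]
If $M$ patterns can be stored, then $D\ge c_0$. For fixed $h$ the expression in braces has mean zero. Symmetrization, the contraction principle \cite[Ch.~11]{BLM13}, Cauchy--Schwarz and (V3) therefore give
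\[
\E D\le\frac2M\,\E\sup_h\sum_{\mu\le M}\varepsilon_\mu h(\xi^\mu)
\le\frac2M\bigg(\sum_{k\le K}\E\sup_{w}\Big|\sum_{\mu\le M}\varepsilon_\mu\sgn\big(w,(\xi^\mu)^{(k)}\big)\Big|^2\bigg)^{1/2}
\le C\Big(\frac NM\Big)^{1/2}.
\]
Take $M$ to be a large multiple of $N$, so that $\E D\le c_0/2$. Changing one example changes $D$ by at most $K^{1/2}/M$. By bounded differences, $\P(D\ge c_0)\le\exp(-c_0^2M/(2K))\le\exp(-N/K)$.
\end{proof}

\section{Storing patterns with thin wedges}\label{s:lower}

Throughout this section the hypotheses of Theorem~\ref{t:lower} hold, $K_0$ is a large constant, and $N$ is sufficiently large. In particular $\ell\le N^{1/300}$ in both cases of the theorem.
\begin{itemize}
\item In \S\ref{ss:wedges} we define the wedges and state Proposition~\ref{p:many}, according to which their unions cut out $2^{M(1-o(1))}$ subsets of the patterns.
\item In \S\ref{ss:second} and \S\ref{ss:light} we prove this proposition.
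\item In \S\ref{ss:repair} we correct the remaining errors and prove Theorem~\ref{t:lower} and Corollary~\ref{c:wide}.
\end{itemize}

\subsection{Construction of the wedges}\label{ss:wedges}

Let $M=\lceil NK(\frac12\log_2K-300\log\ell)\rceil$ and $\lambda=\log2$, and set
\[
J=\Big\lfloor\frac K2-\frac K\ell\Big\rfloor,\quad m=\lceil\ell^2\rceil,\quad B=\ell^{15},\quad\delta=\frac\ell B,\quad\eta=B^{-4},\quad\rho=\frac{B^{15}}J,\quad d=N-\Big\lceil\frac N\ell\Big\rceil.
\]
Split vectors as $x=(\dot x,\ddot x)\in\R^d\times\R^{N-d}$. For a unit vector $v\in\R^{N-d}$, write $s_\mu=(v,\ddot\xi^\mu)$. This coordinate will stand in for the biases, which the committee machine lacks. For $j\le J$ define
\[
I_j=[p_j,q_j]=\big[\tan\phi_j,\tan(\phi_j+2\lambda\Delta)\big],\qquad\phi_j=\frac1B+(j-1)\Delta,\qquad\Delta=\frac{\pi/2-2/B}J.
\]
Then
\begin{equation}\label{e:intervals}
I_j\subseteq[1/B,2B],\qquad|I_j|\le\frac{CB^2}J,\qquad\sum_{j\le J}\frac{|I_j|}{p_j}\le\sum_{j\le J}\frac{C\Delta}{\sin2\phi_j}\le C\log B\le\ell.
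\end{equation}

\begin{dfn}
A \textbf{frame} is a tuple $W=(w_1,\ldots,w_J)$ of vectors in $\R^d$. Its $j$-th wedge \textbf{covers} $(\dot x,s)$ if $(w_j,\dot x)\in sI_j$. Let $u_W(\dot x,s)$ be the indicator that some wedge covers $(\dot x,s)$, and let
\[
U(W)=\big(u_W(\dot\xi^\mu,s_\mu)\big)_{\mu\le M}\in\{0,1\}^M.
\]
The frame is \textbf{light} if each of the $M$ patterns is covered at most $m$ times, and no $(w_j,\dot\xi^\mu)$ is an endpoint of $s_\mu I_j$.
\end{dfn}

\begin{ppn}\label{p:many}
With high probability over the patterns, there is a unit vector $v$ such that all $s_\mu$ are nonzero and
\[
\big|\{U(W):W\text{ is light}\}\big|\ge2^M\exp(-C\delta M).
\]
\end{ppn}

The proof is completed at the end of \S\ref{ss:light}. Call $s$ \textbf{typical} if $\delta\le|s|\le\ell$, and let $\pi_j(s)=\P(g\in sI_j)$. The intervals were chosen so that all typical patterns are covered at the same total rate, and all wedges carry the same load.

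\begin{lem}\label{l:rates}
For typical $s$ we have $\sum_j\pi_j(s)=\lambda+O(\delta)$. If $v$ is uniform on the sphere and independent of the data, then with high probability at most $2\delta M$ of the $s_\mu$ are atypical, and
\begin{equation}\label{e:load}
\max_{j\le J}\sum_{\mu:\,s_\mu\text{ typical}}\pi_j(s_\mu)\le\Big(1+\frac1\ell\Big)\frac{\lambda M}J.
\end{equation}
\end{lem}

\begin{proof}
Let $\psi_s$ be the density of $\arctan(g/s)$, so that $\pi_j(s)$ is its integral over $[\phi_j,\phi_j+2\lambda\Delta]$. For $|s|\le\ell$ we have $|\psi_s'|\le B^C$ on these intervals. Comparing with the integrals over $[\phi_j,\phi_j+\Delta]$ gives
\[
\sum_{j\le J}\pi_j(s)=2\lambda\,\P\big(|s|\tan(1/B)\le g\le|s|\cot(1/B)\big)+O(B^C/J).
\]
For typical $s$ the lower limit is at most $2\delta$ and the upper limit is at least $\ell/2$. This proves the first claim.

With high probability $\|v\|_\infty\le N^{-1/3}$. The Berry--Esseen and Dvoretzky--Kiefer--Wolfowitz inequalities then show that, with high probability, the empirical distribution function of the $s_\mu$ is uniformly within $N^{-1/4}$ of the gaussian one. This gives the second claim. Since the arctangent of a ratio of independent standard gaussians is uniform, $\E\pi_j(g)=2\lambda\Delta/\pi\le\lambda/J$. Moreover $\pi_j(0)=0$ and $|\pi_j'|\le|I_j|$, so the function $\pi_j(s)\Ind{s\text{ typical}}$ has total variation at most $C\ell B^2/J$. Its empirical mean is thus at most $(\lambda+C\ell^{31}N^{-1/4})/J$, which yields \eqref{e:load}.
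\end{proof}

\subsection{Second moment estimate}\label{ss:second}

Let $\gamma$ be the law of a frame with i.i.d.\ $\cN(0,I/d)$ vectors. Call a frame \textbf{regular} if
\[
\big|(w_j,w_k)-\Ind{j=k}\big|\le\eta^2/2\qquad\text{for all }j,k\le J.
\]
For nongaussian disorder we require in addition that $\|w_j\|_\infty\le K^{-10}$ for all $j$. The first condition fails with probability at most $2J^2\exp(-cN\ell^{-240})$, and the second with probability at most $2JN\exp(-cNK^{-20})$. In both cases of the theorem, therefore,
\begin{equation}\label{e:irregular}
\gamma(W\text{ is not regular})\le\exp\big(-N^{1/10}-NK^{-21}\big).
\end{equation}
For two frames, the set of \textbf{matched} indices is
\[
\cM=\cM(W,W')=\big\{k\le J:\sin\angle(w_j,w_k')\le\rho\text{ for some }j\le J\big\}.
\]

\begin{lem}\label{l:poisson}
If $W,W'$ are regular and $s$ is typical, then
\[
\P\big(u_W(\dot\xi,s)=u_{W'}(\dot\xi,s)\big)\le\frac12\exp\bigg(\sum_{k\in\cM}\pi_k(s)+C\delta\bigg).
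\]
\end{lem}

\begin{proof}
The event depends on $4J\le2K$ half-spaces, so by Lemma~\ref{l:clt} we may assume $\dot\xi=g$. Abbreviate $\pi_j=\pi_j(s)$. Consider the events
\[
E_j=\{(w_j,g)\in sI_j\}\quad(j\le J),\qquad E_k'=\{(w_k',g)\in sI_k\}\quad(k\notin\cM).
\]
Let $X$ and $X'$ count how many events of the first and second kind occur. We will show that
\begin{equation}\label{e:void}
\P(X+X'=0)=\exp\bigg(-\sum_{j\le J}\pi_j-\sum_{k\notin\cM}\pi_k\bigg)+O(1/B).
\end{equation}

\emph{Step 1.} Call a pair $(E_j,E_k')$ \emph{bad} if $|(w_j,w_k')|>\eta$. Suppose $E_k'$ lies in $n$ bad pairs. Summing the corresponding $w_j$ with suitable signs and using Cauchy--Schwarz, we get $n^2\eta^2\le\frac32(n+n^2\eta^2/2)$. Hence $n\le6/\eta^2$, and there are at most $6JB^8$ bad pairs. As $k\notin\cM$, the joint density of $(w_j,g)$ and $(w_k',g)$ is at most $1/\rho$. By \eqref{e:intervals},
\begin{equation}\label{e:bad}
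\sum_{\text{bad pairs}}\Big\{\P(E_j\cap E_k')+\pi_j\pi_k\Big\}\le CJB^8\cdot\frac{(\ell B^2/J)^2}\rho\le\frac1{B^2}.
\end{equation}

\emph{Step 2.} Let $T$ be a collection of at most $4m$ of the events, containing no bad pair. The Gram matrix of the corresponding vectors is entrywise within $\eta$ of the identity. On the intersection of these events, each scalar product is at most $2\ell B$ in absolute value. There the joint density of the scalar products differs from the standard gaussian density by a factor $\exp(O(m^2\eta\ell^2B^2))=1+O(1/B)$. Writing $\pi_T$ for the product of the corresponding rates, we obtain
\begin{equation}\label{e:clean}
\P(\text{all events of $T$ occur})=(1+O(1/B))\,\pi_T.
\end{equation}

\emph{Step 3.} Since $\sum_j\pi_j\le1$, \eqref{e:clean} gives $\E\binom Xi\le2/i!$ for $i\le4m$, and likewise for $X'$. Let $\beta(n)=\sum_{i\le m}\binom ni$. Counting quadruples of sets by their union shows that $\beta(n)^4\le\sum_{i\le4m}15^i\binom ni$. So $\beta(X)$ and $\beta(X')$ have bounded fourth moments. The collections $T$ with $|T|\le m$ that do contain a bad pair therefore satisfy
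\[
\sum_T\P(\text{all events of $T$ occur})\le\E\big[\beta(X)\beta(X');\text{ some bad pair occurs}\big]\le C/B,
\]
by H\"older's inequality and \eqref{e:bad}. They also satisfy $\sum_T\pi_T\le e^2/B^2$, again by \eqref{e:bad}.

By the Bonferroni inequalities, $\P(X+X'=0)$ lies between the inclusion--exclusion sums truncated at orders $m-1$ and $m$. We have shown that these are within $O(1/B)$ of the same sums for independent events with the given rates. Those sums are within $2^m/m!$ of $\prod_j(1-\pi_j)\prod_{k\notin\cM}(1-\pi_k)$. Since $\max_j\pi_j\le1/B$, this proves \eqref{e:void}.

The same argument for a single frame, with Lemma~\ref{l:rates}, shows that $\P(u_W=0)$ and $\P(u_{W'}=0)$ equal $1/2+O(\delta)$. Hence
\[
\P(u_W=u_{W'})=1-\P(u_W=0)-\P(u_{W'}=0)+2\P(u_W=u_{W'}=0)\le2\P(X+X'=0)+O(\delta).
\]
The lemma now follows from \eqref{e:void}, because $e^{-2\lambda}=1/4$.
\end{proof}

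For $\sigma\in\{0,1\}^M$, let $Z(\sigma)=\gamma(W\text{ is regular and }U(W)=\sigma)$.

\begin{cor}\label{c:collision}
With high probability over the patterns and a uniform $v$, we have $\sum_\sigma Z(\sigma)^2\le2^{-M}\exp(C\delta M)$.
\end{cor}

\begin{proof}
Condition on $(s_\mu)$ satisfying the conclusions of Lemma~\ref{l:rates}, and let $L$ be the right-hand side of \eqref{e:load}. The $\dot\xi^\mu$ are i.i.d.\ and independent of $(s_\mu)$. We use Lemma~\ref{l:poisson} for typical $s_\mu$ and the trivial bound for the others, to get
\[
\E\bigg[\sum_\sigma Z(\sigma)^2\,\bigg|\,(s_\mu)\bigg]\le2^{-M}e^{C\delta M}\iint e^{L|\cM(W,W')|}\,d\gamma(W)\,d\gamma(W').
\]
A uniform direction in $\R^d$ makes an angle of sine at most $\rho$ with a given line with probability at most $\rho^{d-1}$. Given $W$, the events $\{k\in\cM\}$ are independent. So the double integral is at most $(1+J\rho^{d-1}e^L)^J$. By the choice of parameters,
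\[
L\le N(\ell-300\log\ell),\qquad(d-1)\log(1/\rho)-2\log J\ge N(\ell-227\log\ell).
\]
The integral is thus at most $(1+1/J)^J\le e$. We conclude by Markov's inequality, as $\delta M\ge N$.
\end{proof}

\subsection{The volume of light frames}\label{ss:light}

When $N$ is very large compared with $K$, a frame drawn from $\gamma$ covers some patterns close to $J$ times. With equal output weights we could not afford to correct an error at such a pattern. The next lemma shows that these frames can be avoided at a negligible cost.

\begin{lem}\label{l:light}
Fix patterns with $|\dot\xi^\mu|^2\le2d$ and $|\ddot\xi^\mu|^2\ge(N-d)/2$ for all $\mu\le M$. With probability at least $1/2$ over a uniform $v$, all $s_\mu$ are nonzero and
\[
\gamma(W\text{ is light})\ge\tfrac12\exp(-NK^{-21}).
\]
\end{lem}

\begin{proof}
Let $S_\mu$ be the slab $\{w:|(w,\dot\xi^\mu)|\le|s_\mu|/(2B)\}$, and let $e^{-c_\mu}$ be its measure under $\cN(0,I/d)$. Then $c_\mu\le C+(\log(B/|s_\mu|))_+$. Under the law of $v$, each $s_\mu$ has density bounded by $C$. So all $s_\mu$ are nonzero almost surely, and $\E_vc_\mu\le C\log B$. With probability at least $1/2$ we therefore have $\sum_\mu c_\mu\le MK$. Fix such a $v$.

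We sample a frame sequentially. Call a pattern \emph{saturated} once it has been covered $m$ times. Draw $w_j$ from $\cN(0,I/d)$ conditioned to lie in $S_\mu$ for every currently saturated $\mu$, and let $\tilde\gamma$ be the resulting law. Since $p_j\ge1/B$, a saturated pattern is never covered again. Thus $\tilde\gamma$-almost every frame is light.

Given the past, the law of $w_j$ is symmetric and log-concave. By Pr\'ekopa's theorem, so is the law of $(w_j,\dot\xi^\mu)/s_\mu$, whose density at $t>0$ is then at most $1/(2t)$. The $j$-th wedge therefore covers pattern $\mu$ with conditional probability at most $|I_j|/p_j$. The exponential Markov inequality and \eqref{e:intervals} give
\[
\tilde\gamma(\mu\text{ is ever saturated})\le e^{-m}\prod_{j\le J}\Big(1+\frac{2|I_j|}{p_j}\Big)\le K^2e^{-\ell^2}.
\]
By \v Sid\'ak's inequality \cite{Sid67}, the centered gaussian measure of an intersection of symmetric slabs is at least the product of their measures. Hence
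\[
\KL(\tilde\gamma\,|\,\gamma)\le J\sum_{\mu\le M}c_\mu\,\tilde\gamma(\mu\text{ is ever saturated})\le MK^4e^{-\ell^2}\le NK^{-21},
\]
and \eqref{e:dpi} gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:many}]
With high probability the patterns satisfy the norm bounds of Lemma~\ref{l:light}, and are such that the conclusion of Corollary~\ref{c:collision} holds with probability greater than $1/2$ over $v$. Some $v$ then satisfies both conclusions. By \eqref{e:irregular}, the frames that are both light and regular have $\gamma$-measure at least $\frac14\exp(-NK^{-21})\ge e^{-\delta M}$. Let $\mathcal U=\{U(W):W\text{ is light}\}$. By Cauchy--Schwarz,
\[
e^{-2\delta M}\le\bigg(\sum_{\sigma\in\mathcal U}Z(\sigma)\bigg)^2\le|\mathcal U|\,2^{-M}e^{C\delta M}.\qedhere
\]
\end{proof}

\subsection{Correction of the remaining errors}\label{ss:repair}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
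Let $t=\lfloor N/\ell^2\rfloor$, and let $\kappa<1$ be the largest mass of an atom of $\xi_1$. On a subspace of dimension at most $t$, some $t$ coordinates determine all the others. So $\xi$ lies in a given such subspace with probability at most $\kappa^{N-t}$. Since $\binom M{t+1}\le e^{CN/\ell}$, with high probability every $t+1$ patterns are linearly independent. Fix patterns with this property and with the property of Proposition~\ref{p:many}, and fix the vector $v$ given there.

The vector $\sigma=(\Ind{y_\mu=\sgn s_\mu})_{\mu\le M}$ is uniform on $\{0,1\}^M$. Let $D$ be its Hamming distance to $\mathcal U$. Bounded differences gives
\[
e^{-C\delta M}\le\P(D=0)\le\exp\big(-2(\E D)^2/M\big),
\]
and a second application gives $D\le C\delta^{1/2}M$ with high probability. Choose a light frame $W$ such that $U(W)$ and $\sigma$ differ on a set $E$ with $|E|\le C\ell^{-7}M$.

Write $s=(v,\ddot x)$, and consider the following sum of $2J+1$ votes without biases:
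\[
h(x)=\sgn(-s)+\sum_{j\le J}\Big\{\sgn\big((w_j,\dot x)-p_js\big)+\sgn\big(q_js-(w_j,\dot x)\big)\Big\}.
\]
If pattern $\mu$ is covered $n_\mu$ times, then $h(\xi^\mu)=(2n_\mu-1)\sgn s_\mu$. So $h(\xi^\mu)$ has sign $y_\mu$ for $\mu\notin E$, and $|h(\xi^\mu)|<2m$ for all $\mu$.

We finish with Baum's construction. Partition $E$ into $\lceil|E|/t\rceil$ groups of size at most $t$. For a group $T$, linear independence provides a vector $w$ with $(w,\xi^\mu)=0$ exactly when $\mu\in T$, and a vector $w^*$ with $(w^*,\xi^\mu)=y_\mu$ for $\mu\in T$. For small $\tau>0$,
\[
\sgn(w+\tau w^*,\xi^\mu)+\sgn(-w+\tau w^*,\xi^\mu)=2y_\mu\Ind{\mu\in T}\qquad\text{for all }\mu\le M.
\]
Adding $m$ copies of this pair for each group corrects every error. The number of units used is at most
\[
2J+1+2m\big(1+CK\ell^{-4}\big)\le K.
\]
An even number of units remain, and we fill them with cancelling pairs $\pm w$ for a generic $w$. Normalizing the weight vectors gives a committee machine that stores $M$ patterns.
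\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:wide}]
The lower bound for $\cT$ is Theorem~\ref{t:lower}. The probability that $\cT$ stores $n$ patterns is at most $2^{-n}\gr(n)$, so \eqref{e:growth} gives the upper bound. Once the signs of all preactivations of a ReLU network are fixed on the sample, its outputs are signs of linear functions of the $p=(N+1)K+1$ parameters $a_0,a_kw_k,a_kb_k$. By (V1), $\cR$ thus has at most $(en/(N+1))^{(N+1)K}(en/(p+1))^{p+1}$ restrictions to $n>p$ points. This gives the upper bound for $\cR$.

For the lower bound, use the identity $a_++b_+-(a+b)_+=\min\{|a|,|b|\}\Ind{ab<0}$. It turns each pair of threshold units above into three ReLUs, whose signed sum is positive on the patterns in the wedge (or in the group $T$) and zero on the others. Run the construction with $K$ replaced by the largest odd integer below $2K/3$. Take $\sigma_\mu=\Ind{y_\mu=1}$, and choose the groups to have constant label. Give weight one to each wedge, a large weight of the appropriate sign to each group, and take $a_0<0$ close to zero. The resulting network stores all the patterns and has at most $K$ units.
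\end{proof}

\section{Noise stability of two-layer networks}\label{s:noise}

This section concerns the vector $z\sim\cN(0,Q)$ of preactivations, where $Q$ is any $K\times K$ positive semidefinite matrix with unit diagonal and $K$ is large. We construct a noisy copy of $z$ that retains only about $\frac12K\log K$ nats of information, yet preserves the value of every function
\begin{equation}\label{e:F}
F(z)=\sgn\bigg(a_0+\sum_{k\le K}a_k\sgn(z_k-b_k)\bigg).
\end{equation}

\begin{ppn}\label{p:noise}
For every $Q$ there are $K\times K$ matrices $T$ and $\Sigma\succ0$, with $\|T\|\le2K^{1/2}$, such that $z'=Tz+\Sigma^{1/2}g$ (with $g$ independent of $z$) has the following properties.
\begin{enumerate}[(a)]
\item The covariance of $z'$ is $Q'=Q+K^{-4}I$, and $\E|z-z'|^2\le C/\ell$.
\item The mutual information $I(z;z')=\frac12\log(\det Q'/\det\Sigma)$ is at most $\frac12K\ell+CK\log\ell$.
\item Every $F$ of the form \eqref{e:F} satisfies $\P(F(z)\ne F(z'))\le C/\ell$.
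\end{enumerate}
\end{ppn}

We choose a noise level for each unit in \S\ref{ss:scales}, recall the case of independent units in \S\ref{ss:peres}, and prove the proposition in \S\ref{ss:noiseproof}.

\subsection{Choice of scales}\label{ss:scales}

Define
\[
\theta_k=\max\Big\{\frac1K,\ \min_{j\ne k}(1-Q_{jk}^2)^{1/2}\Big\},\qquad\bar r_k=\frac{(\theta_k/K)^{1/2}}{\ell^3},\qquad\underline r=\frac1{K\ell^3}.
\]
Note that $\underline r\le\bar r_k\le\min\{\theta_k,K^{1/2}\underline r\}$. The first lemma expresses that neighboring units share their cost.

\begin{lem}\label{l:det}
We have $\det(Q+\diag(\theta_k^2))\le6^{K/2}\prod_k\theta_k$.
\end{lem}

\begin{proof}
The matrix is the covariance of the variables $X_k=z_k+\theta_kg_k$. In any ordering of the indices, its determinant is the product over $k$ of the variance of $X_k$ given the preceding variables. Each factor is at most $2$. If $j$ attains the minimum in the definition of $\theta_k$, then $\theta_j\le\theta_k$, and so $\Var(X_k-Q_{jk}X_j)\le3\theta_k^2$. The index $j$ precedes $k$ in exactly one of the orderings $1,\ldots,K$ and $K,\ldots,1$. Multiplying the two expansions bounds the squared determinant by $\prod_k6\theta_k^2$.
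\end{proof}

For $r\in(0,\infty)^K$, put
\[
R=\diag(r_k),\qquad G=R^{-1}QR^{-1},\qquad P=G(I+G)^{-1},\qquad\Phi(r)=\tfrac12\log\det(I+G).
\]
Then $\Phi(r)=I(z;z+Rg)$, and $RPR$ is the conditional covariance of $z$ given $z+Rg$. Also $0\preceq P\preceq I$, so
\begin{equation}\label{e:hs}
\sum_{j,k\le K}P_{jk}^2\le K.
\end{equation}
Linear dependencies among the units can make $P_{kk}$ very small at $r=\bar r$. In that case, however, $r_k$ can be lowered at little cost in information.

\begin{lem}\label{l:scales}
There exists $r\in\prod_k[\underline r,\bar r_k]$ such that $\Phi(r)\le\frac12K\ell+CK\log\ell$, and $P_{kk}\ge1/\ell$ whenever $r_k>\underline r$.
\end{lem}

\begin{proof}
We have $\Phi(r)=\frac12\log\det(Q+R^2)-\sum_k\log r_k$. Since $\bar r_k\le\theta_k$, Lemma~\ref{l:det} gives
\[
\Phi(\bar r)\le\frac K4\log6+\frac12\sum_k\log\theta_k-\sum_k\log\bar r_k=\frac K4\log6+\frac{K\ell}2+3K\log\ell.
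\]
Let $r$ minimize $\Phi(r)+\ell^{-1}\sum_k\log r_k$ over the box. As $\bar r_k/r_k\le K^{1/2}$, we have $\Phi(r)\le\Phi(\bar r)+K/2$. Differentiation gives $\partial\Phi/\partial\log r_k=-P_{kk}$. If $r_k>\underline r$, then $r_k$ can be decreased within the box, so minimality forces $P_{kk}\ge1/\ell$.
\end{proof}

\subsection{Independent units}\label{ss:peres}

The next lemma is known. We include the proof because we need unequal resampling rates.

\begin{lem}[{\cite{Per04,BOW10}}]\label{l:peres}
Let $\sigma$ be a vector of independent, possibly biased, signs. Form $\sigma'$ by resampling each coordinate $k$ independently with probability $\epsilon_k\le1/n$, where $n$ is a positive integer. If $\Psi$ is the sign of an affine function, then $\P(\Psi(\sigma)\ne\Psi(\sigma'))\le n^{-1/2}$.
\end{lem}

\begin{proof}
Take independent copies $\sigma^0,\sigma^1$ of $\sigma$. Independently for each $k$, assign $k$ to at most one of $n$ groups, each group having probability $\epsilon_k$. For $\tau\in\{0,1\}^n$, let $\sigma^\tau$ agree with $\sigma^{\tau_i}$ on group $i$, and with $\sigma^0$ on the unassigned coordinates. If $\tau,\tau'$ are adjacent in the cube, then $(\sigma^\tau,\sigma^{\tau'})$ has the law of $(\sigma,\sigma')$.

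Given the groups and $\sigma^0,\sigma^1$, the map $\tau\mapsto\Psi(\sigma^\tau)$ is the sign of an affine function, so it is monotone in each variable. Its influences are therefore the absolute values of its degree one Fourier coefficients, and they sum to at most $n^{1/2}$. So this map changes value on at most a fraction $n^{-1/2}$ of the edges of the cube.
\end{proof}

\begin{cor}\label{c:indep}
Let $\omega=\ell^{-4}$. Let $g,g'$ be independent standard gaussian vectors, and suppose $|t_k|\le\ell^{3/2}$ for all $k$. Put $\sigma_k=\sgn(g_k-t_k)$ and $\sigma_k'=\sgn(g_k\cos\omega+g_k'\sin\omega-t_k)$. If $\Psi$ is the sign of an affine function, then $\P(\Psi(\sigma)\ne\Psi(\sigma'))\le C/\ell$.
\end{cor}

\begin{proof}
In polar coordinates one sees that $\phi\mapsto g_k\cos\phi+g_k'\sin\phi$ crosses the level $t_k$ on average $(\omega/\pi)e^{-t_k^2/2}$ times during $[0,\omega]$. This bounds $\P(\sigma_k\ne\sigma_k')$. With $p=\P(\sigma_k=1)$, we have $2p(1-p)\ge ce^{-t_k^2/2}/(1+|t_k|)$. Two signs with the same law have their joint law determined by the probability that they differ. So $\sigma_k'$ arises from $\sigma_k$ by resampling with probability
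\[
\epsilon_k=\frac{\P(\sigma_k\ne\sigma_k')}{2p(1-p)}\le C\omega\ell^{3/2}\le\ell^{-2}.
\]
Apply Lemma~\ref{l:peres} with $n=\lfloor\ell^2\rfloor$.
\end{proof}

\subsection{Dependent units}\label{ss:noiseproof}

\begin{proof}[Proof of Proposition~\ref{p:noise}]
\emph{Step 1: the noise.} Take $r$ from Lemma~\ref{l:scales}, and let $Y=z+Rg$. Write
\[
z=u+\zeta,\qquad u=\E(z\,|\,Y)=Q(Q+R^2)^{-1}Y.
\]
The residual $\zeta\sim\cN(0,RPR)$ is independent of $Y$. Take an independent copy $\zeta'$ of $\zeta$ and an independent standard gaussian vector $g'$. With $\omega=\ell^{-4}$, set
\[
z^\circ=u+\zeta\cos\omega+\zeta'\sin\omega,\qquad z'=z^\circ+K^{-2}g'.
\]
The pair $(z,z')$ is jointly gaussian, and $\E(z'\,|\,z)=Tz$ for
\[
T=I-(1-\cos\omega)R(I+G)^{-1}R^{-1}.
\]
Since $r_j/r_k\le K^{1/2}$, we have $\|T\|\le2K^{1/2}$. Let $\Sigma\succeq K^{-4}I$ be the covariance of $z'-Tz$.

We have $z^\circ\sim\cN(0,Q)$ and $\E|z-z'|^2\le2\sum_kr_k^2+K^{-3}\le C/\ell$, which proves (a). Part (b) follows from Lemma~\ref{l:scales} and the chain rule:
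\[
I(z;z')\le I(z;Y)+I(z;z^\circ\,|\,Y)\le\Phi(r)+K\log(1/\sin\omega).
\]

\emph{Step 2: the active units.} Fix $F$, and define
\[
A=\{k:|u_k-b_k|\le\ell r_k\},\qquad V=\{k:r_k>\underline r\}.
\]
Since $\Var\zeta_k\le r_k^2$, we have $|\zeta_k|\le\ell r_k$ for all $k$ except with probability $2Ke^{-\ell^2/2}\le1/\ell$. This event is independent of $u$. On it, $k\in A$ implies $|z_k-b_k|\le2\ell r_k$. Bounding the one- and two-dimensional densities of $z$, we get
\[
\P(k\in A)\le C\ell r_k,\qquad\P(j,k\in A)\le\frac{C\ell^2r_jr_k}{(1-Q_{jk}^2)^{1/2}}.
\]
The first bound gives $\P(A\not\subseteq V)\le CK\ell\underline r\le C/\ell$. If $j\ne k$ both lie in $V$, then $\theta_j$ and $\theta_k$ exceed $1/K$, and so both are at most $(1-Q_{jk}^2)^{1/2}$. The second bound then gives $\P(j,k\in A)\le C/(K\ell^4)$. By \eqref{e:hs} and Lemma~\ref{l:scales},
\begin{equation}\label{e:decorrelate}
D^2=\sum_{\substack{j,k\in A\cap V\\ j\ne k}}\frac{P_{jk}^2}{P_{jj}P_{kk}}\qquad\text{satisfies}\qquad\E D^2\le\ell^2\cdot K\cdot\frac C{K\ell^4}=\frac C{\ell^2}.
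\end{equation}

\emph{Step 3: reduction to independent units.} Condition on $u$, which determines $A$ and $D$, and suppose that $A\subseteq V$. Except with probability $2/\ell$, every unit $k\notin A$ outputs $\sgn(u_k-b_k)$ at both $z$ and $z^\circ$. Up to this error we may replace $F$ by the sign of an affine function of the outputs in $A$.

The correlation matrix of $(\zeta_k)_{k\in A}$ is at Hilbert--Schmidt distance $D$ from the identity. By \eqref{e:tv}, at a cost $4D$ in total variation, we may replace $(\zeta_k,\zeta_k')_{k\in A}$ by independent gaussians with the same variances. The standardized thresholds satisfy
\[
\frac{|b_k-u_k|}{r_kP_{kk}^{1/2}}\le\ell^{3/2}\qquad(k\in A).
\]
Corollary~\ref{c:indep} therefore gives $\P(F(z)\ne F(z^\circ)\,|\,u)\le4D+C/\ell$. Averaging over $u$ and using \eqref{e:decorrelate}, we find $\P(F(z)\ne F(z^\circ))\le C/\ell$. Finally, each $z_k^\circ$ is standard gaussian, so passing from $z^\circ$ to $z'$ changes the output of some unit with probability at most $C/K$. This proves (c).
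\end{proof}

\section{Metric entropy, sharp threshold, and universality}\label{s:upper}

We now assume \eqref{e:range}, with $K_0$ large.
\begin{itemize}
\item In \S\ref{ss:regularize} we set aside the few input coordinates that obstruct the central limit theorem.
\item In \S\ref{ss:entropy} we apply the noise of Proposition~\ref{p:noise} to the weights, and prove Theorem~\ref{t:entropy}.
\item In \S\ref{ss:main} we pass from the pattern distribution to the sample, and prove Theorem~\ref{t:main}.
\end{itemize}

\subsection{Reduction to delocalized weights}\label{ss:regularize}

Let $H\subseteq[N]$, and let $W$ be a matrix with rows $w_1,\ldots,w_K\in\R^{H^c}$. We write $\mathcal G(H,W)$ for the class of functions
\begin{equation}\label{e:head}
f_W(x)=\sgn\bigg(a_0+\sum_{k\le K}a_k\sgn\big(c_k(w_k,x_{H^c})-b_k(x_H)\big)\bigg),
\end{equation}
where the $a_k$ are real, $c_k\in\{0,1\}$, and the $b_k$ are affine functions.

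\begin{lem}\label{l:regularize}
Suppose $K\le N^{1/100}$. Every $f\in\cT$ is within distance $C/K$ of some $f_W\in\mathcal G(H,W)$, where $|H|\le2K^{26}$, the rows of $W$ are unit vectors, and its entries are at most $K^{-12}$ in absolute value.
\end{lem}

\begin{proof}
Start with $H=\varnothing$ and let $n=K^{25}$. Call the restriction of a weight vector of $f$ to $H^c$ its \emph{tail}. Suppose some unit has been charged fewer than $2n$ times, and its tail has a coordinate whose absolute value exceeds $K^{-12}$ times the norm of the tail. Then move that coordinate into $H$ and charge it to the unit. Repeat as long as possible. At the end $|H|\le2K^{26}$.

A unit with fewer than $2n$ charges either has zero tail, and we set $c_k=0$, or has the required form with $c_k=1$ after rescaling.

Consider a unit with $2n$ charges, and let $\tau>0$ be the norm of its tail just after the $n$-th charge. Its first $n$ charged weights exceed $K^{-12}\tau$ in absolute value. Its final tail has norm at most $\tau(1-K^{-24})^{n/2}\le\tau e^{-K/2}$. By Chebyshev's inequality, the tail contributes more than $K^{-13}\tau$ in absolute value with probability at most $K^{26}e^{-K}$.

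We use the Kolmogorov--Rogozin inequality \cite[Ch.~2]{Pet95}: if each of $n$ independent variables gives mass at most $1-c$ to every interval of length $t$, then their sum gives mass at most $C(cn)^{-1/2}$ to every such interval. Since $\xi_1$ is not constant, this applies to the first $n$ charged terms with $t=2K^{-13}\tau$. So deleting the tail changes the output of the unit with probability at most $CK^{-12}$. We delete it and set $c_k=0$. Whenever $c_k=0$, we let $w_k$ be the unit vector with equal positive entries.
\end{proof}

For gaussian disorder we do not use this lemma. In that case we take $H=\varnothing$, and write $f$ itself in the form \eqref{e:head} with unit rows.

\subsection{Metric entropy}\label{ss:entropy}

\begin{proof}[Proof of Theorem~\ref{t:entropy}]
We may assume $\epsilon\le1/4$. It suffices to bound the size of any finite $\mathcal P\subseteq\cT$ whose pairwise distances exceed $\epsilon$. For $f\in\mathcal P$, take $H,W,f_W$ as in \S\ref{ss:regularize}, and let $d=N-|H|$. Apply Proposition~\ref{p:noise} to $Q=WW^{\mathsf T}$, and set
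\[
W'=TW+d^{-1/2}\Sigma^{1/2}\Gamma,
\]
where $\Gamma$ is a $K\times d$ matrix of independent standard gaussians. Let $f_{W'}$ be the function \eqref{e:head} with $W'$ in place of $W$ and the other parameters unchanged.

\emph{Step 1: the perturbed network is close to $f$.} We claim that
\begin{equation}\label{e:close}
\E\dist(f_W,f_{W'})\le C\big(\ell^{-1}+(K/N)^{1/2}\big).
\end{equation}
Condition on $\xi_H$. The two networks become $F(Wx)$ and $F(W'x)$, where $x=\xi_{H^c}$ and $F$ has the form \eqref{e:F}. First let $x$ be gaussian. Then $z=Wx\sim\cN(0,Q)$, and the conditional law of $W'x$ given $x$ is $\cN(Tz,\Sigma|x|^2/d)$. By \eqref{e:tv}, its total variation distance from $\cN(Tz,\Sigma)$ is at most $2K^{1/2}\big||x|^2/d-1\big|$, which has mean at most $C(K/N)^{1/2}$. So \eqref{e:close} follows from Proposition~\ref{p:noise}(c).

For general disorder, note that $\E\|W'-W\|_{\HS}^2=\E|z-z'|^2\le C/\ell$. The entries of $TW$ are bounded by $\|T\|K^{1/2}K^{-12}\le2K^{-11}$. The entries of $W'-TW$ are centered gaussians of variance at most $2/d\le4K^{-100}$. Except with probability $C/\ell$, therefore, the $2K$ rows of $W$ and $W'$ satisfy the hypotheses of Lemma~\ref{l:clt}. That lemma reduces \eqref{e:close} to the gaussian case.

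Let $\Lambda_f$ be the law of the pair $(H,W')$. Let $E_f$ be the set of pairs, with this $H$, for which $\dist(f,f_{W'})\le\epsilon/3$. For large $K_0$, \eqref{e:close} and Markov's inequality give $\Lambda_f(E_f)\ge1-\epsilon$.

\emph{Step 2: a common reference measure.} Let $\mathcal S$ be the set of positive definite $K\times K$ matrices with entries in $K^{-6}\mathbb Z\cap[-2,2]$, so that $\log|\mathcal S|\le CK^2\ell$. Define a law $\Pi$ on pairs $(H,W')$ as follows. Choose $H$ uniformly among sets of size at most $2K^{26}$, or take $H=\varnothing$ in the gaussian case. Choose $S\in\mathcal S$ uniformly, and give $W'$ independent $\cN(0,S/d)$ columns. The law $\Pi$ does not depend on $f$.

Rounding the entries of $Q'+\frac12K^{-4}I$ produces $S\in\mathcal S$ with $Q'\preceq S\preceq2Q'$. The law of $W'$ under $\Lambda_f$ has relative entropy, with respect to $\cN(0,S/d)^{\otimes d}$, equal to
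\[
\frac d2\bigg\{\log\frac{\det S}{\det\Sigma}+\tr\Big(S^{-1}\big(\Sigma+TQT^{\mathsf T}\big)\Big)-K\bigg\}\le d\Big\{I(z;z')+\frac K2\log2\Big\}.
\]
Here we used $\Sigma+TQT^{\mathsf T}=Q'$. The choices of $S$ and $H$ add at most $CK^2\ell+NK$. By Proposition~\ref{p:noise}(b) and \eqref{e:dpi},
\begin{equation}\label{e:ball}
\log\frac1{\Pi(E_f)}\le\frac1{1-\epsilon}\Big\{\frac{NK\ell}2+CNK\log\ell+CK^2\ell\Big\}.
\end{equation}

\emph{Step 3: the sets $E_f$ have small overlap.} Fix $(H,W')$. In the class $\mathcal G(H,W')$, the $k$-th unit is a half-space in the $|H|+1$ variables $x_H$ and $(w_k',x_{H^c})$. By (V2), these half-spaces have a $K^{-2}$-net of size $K^{C(|H|+2)}$. By (V1), the output layer computes one of at most $e^{CK^2}$ functions on $\{-1,+1\}^K$. So $\mathcal G(H,W')$ has a $(1/K)$-net of size at most $\exp(CK^2+NK)$.

If $(H,W')\in E_f$, then $f$ is within $\epsilon/3+1/K\le\epsilon/2$ of a point of this net. Distinct members of $\mathcal P$ need distinct points. Hence
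\[
\sum_{f\in\mathcal P}\Pi(E_f)\le\exp(CK^2+NK).
\]
Combining this with \eqref{e:ball} gives
\[
\frac{\log|\mathcal P|}{NK\ell}\le\frac1{2(1-\epsilon)}+C\Big(\frac{\log\ell}\ell+\frac KN\Big)\le\frac12+\epsilon
\]
when $K_0$ is large.
\end{proof}

\subsection{Sharp threshold}\label{ss:main}

It remains to rule out that a network gains from the details that the net discards. For this we use a double sampling argument with a large auxiliary sample.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The lower bound follows from Theorem~\ref{t:lower}, and $\cC\subseteq\cT$. For the upper bound, assume $\epsilon\le1/4$ and let $M=\lfloor(\frac12+\epsilon)NK\log_2K\rfloor$. Let $h_2$ be the binary entropy function in bits. Choose $\delta\in(0,1/2)$ such that
\[
\Big(\frac12+\epsilon\Big)\big(1-h_2(\delta)\big)\ge\frac12+\frac\epsilon2.
\]
Let $n\ge4/\epsilon$ be a large integer, to be chosen depending only on $\epsilon$. For $K_0\ge n$ large enough, Theorem~\ref{t:entropy} provides a deterministic $(1/n)$-net $\mathcal P\subseteq\cT$ of size at most $K^{(1/2+\epsilon/4)NK}$. Since the labels are uniform, the probability that some member of $\mathcal P$ makes at most $\delta M$ errors on the first $M$ examples is at most
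\[
|\mathcal P|\,2^{-M(1-h_2(\delta))}\le2K^{-\epsilon NK/4}.
\]
Suppose this does not occur, and some $f\in\cT$ stores $M$ patterns. Then the following event $E$ occurs: for some $f,f'\in\cT$ with $\dist(f,f')\le1/n$, the set $\{f\ne f'\}$ contains at least $\delta M$ of the first $M$ patterns.\footnote{This event is a projection of a Borel set, so it is measurable for the completed measure. The same holds for $E'$.}

Let $E'$ be the event that some set $\{f\ne f'\}$, with $f,f'\in\cT$, contains at least $\delta M$ of the first $M$ patterns and at most $3M$ of the first $nM$. Conditioning on the first $M$ patterns and applying Markov's inequality to the others gives $\P(E')\ge\P(E)/2$.

Now condition on the unordered collection of the first $nM$ patterns. By \eqref{e:growth} and $n\le K\le N$, the sets $\{f\ne f'\}$ have at most $\gr(nM)^2\le e^{C_1M}$ traces on this collection, where $C_1$ is an absolute constant. A given trace of size at most $3M$ contains at least $\delta M$ of the first $M$ patterns with probability at most $2^M(3/n)^{\delta M}$. We choose $n$ so large that $2e^{C_1}(3/n)^\delta\le1/2$. Then $\P(E)\le2^{1-M}$, and hence $M_\star(\cT)<M$ with high probability.
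\end{proof}

\end{document}
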